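\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thmInt}{Theorem}
\renewcommand{\thethmInt}{\Alph{thmInt}}
\newtheorem{corInt}[thmInt]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ch}{Ch}
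\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fam}{Fam}
\DeclareMathOperator{\Ph}{Ph}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Derived categories without enhancements]{Recovering derived categories from perfect complexes without enhancements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compactly generated triangulated category whose compact objects are the perfect complexes on a quasi-projective variety of positive dimension is triangle equivalent to the unbounded derived category of that variety. No enhancement is assumed, and the existence of one is a consequence. The same method shows that the Morita theorem for derived categories holds in arbitrary triangulated categories for a large class of rings, including polynomial rings, integral group rings and Weyl algebras.
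\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By a theorem of Canonaco, Ornaghi and Stellari \cite{COS}, the existence and the uniqueness of an enhancement of a triangulated category do not depend on whether dg or $A_\infty$ categories are used. For the derived categories of algebraic geometry, uniqueness is known in great generality \cite{LO,CNS1}. Such results compare two enhancements. They give no information about a category which is not already known to have one, and triangulated categories without enhancements do exist \cite{MSS,RV}.

The difficulty is most visible in the passage from the compact objects $\bT^c$ to a compactly generated category $\bT$. If $\bT$ has an enhancement, it is recovered as an ind-completion. If only the triangulated structure is given, there is no such construction. The prototype of this problem is Margolis' conjecture for the stable homotopy category \cite{Ma}. Canonaco, Neeman and Stellari \cite{CNS2} study it for a class of categories which includes the derived categories of schemes, and their reconstruction theorem assumes enhancements on both sides. Our first result removes this assumption in the basic geometric case.

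\begin{thmInt}\label{A}
Let $\cX$ be a quasi-projective scheme over a field or over $\ZZ$, none of whose associated points is closed (for instance, a quasi-projective variety of positive dimension). Let $\bT$ be a compactly generated triangulated category. If $\bT^c$ is triangle equivalent to $\Perf(\cX)$, then $\bT$ is triangle equivalent to $\bD(\Qcoh(\cX))$.
\end{thmInt}

For rings it is not even necessary to know the compact objects. Keller's form \cite{Ke} of Rickard's Morita theorem \cite{Ri} recognizes the derived category of a ring among the \emph{algebraic} triangulated categories by means of a tilting object. For the following rings we can delete the word ``algebraic''.

\begin{thmInt}\label{B}
Let $R$ be a ring which is countable, or of countable dimension over a field. Assume one of the following:
\begin{enumerate}
\item $R$ contains a non-zero-divisor $x$ with $\bigcap_l Rx^l=0$;
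\item $R$ is commutative and noetherian, and no associated prime is maximal.
\end{enumerate}
Let $\bT$ be a triangulated category with coproducts and with a compact generator $G$ such that $\Hom(G,G)\cong R$ and $\Hom(G,G[n])=0$ for $n\ne0$. Then $\bT$ is triangle equivalent to $\bD(\Mod R)$.
\end{thmInt}

This covers finitely generated commutative domains of positive dimension, integral group rings of countable groups, Weyl algebras and enveloping algebras of non-zero finite dimensional Lie algebras. Both theorems follow from a statement about t-structures.

\begin{thmInt}\label{C}
Let $\bA$ be $\Qcoh(\cX)$ or $\Mod R$, with $\cX$ and $R$ as above. Let $\bT$ be a triangulated category with countable products and coproducts, and with a non-degenerate t-structure whose heart is $\bA$. Assume that:
\begin{enumerate}
\item[(a)] $\bT^{\ge0}$ is closed under countable coproducts;
\item[(b)] for some $d$, countable products of objects of $\bT^{\le0}$ lie in $\bT^{\le d}$;
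\item[(c)] $H^0\colon\Hom(Y,I)\to\Hom(H^0Y,I)$ is bijective for every $Y\in\bT$ and every injective $I\in\bA$.
\end{enumerate}
Then the inclusion of the heart extends to a t-exact triangle equivalence $\bD(\bA)\to\bT$.
\end{thmInt}

Here is the idea of the proof. A bounded below complex in $\bA$ has a convolution in $\bT$, but convolutions are not functorial. The ambiguity comes from morphisms which go backwards along the complex. We enlarge the terms $X^a$ to subobjects of large products $(X^a)^\lambda$, cut out by an increasing family of stationary sets. The original complex is a retract of the new one in $\lambda$ ways, and any backward morphism vanishes on almost all of these retracts. This kills the obstruction to functoriality. Unbounded complexes bring a further ambiguity, given by phantom maps. We show that the cohomology of the category of complexes with coefficients in phantom maps is zero.

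\subsection*{Applications and further developments}
Combining our results with \cite{CNS1} and \cite{COS}, we get an existence theorem for enhancements.

\begin{corInt}
Every category $\bT$ as in Theorem \ref{A}, \ref{B} or \ref{C} has a unique dg enhancement and a unique $A_\infty$ enhancement.
\end{corInt}

No linearity over a field is assumed or asserted, and the ground field may have any cardinality. Our method needs the absence of a socle, and its last step needs a countability condition. So it says nothing about finite dimensional algebras or complete local rings. We do not treat Margolis' original conjecture.

\subsection*{Related work}
The known constructions of a realization functor use a filtered enhancement \cite{BBD}, stronger axioms \cite{Ne1}, or a hereditary heart \cite{CR}. A t-structure by itself does not force an enhancement to be unique \cite{RSV}. Margolis' conjecture was proved for categories with a model in \cite{SS}, and was reduced to a square-zero extension problem in \cite{CS}. We use the same reduction.

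The square-zero ambiguity of convolutions is familiar from weight complexes \cite{Bo}. The idea of removing it by an orthogonality condition is Orlov's \cite{Or}. His orthogonality comes from ample line bundles, and does not apply to arbitrary quasi-coherent sheaves. Ours comes from the theory of infinite abelian groups: Chase's argument on products \cite{Cha}, slender modules and stationary sets \cite{EM}, and the summation criterion of \cite{JL}. The test for distinguished triangles in Section \ref{ss:exact} goes back to Heller \cite{He}.

\subsection*{Plan of the paper}
Section \ref{s:prel} sets up the cohomological and combinatorial tools. Section \ref{s:plus} constructs the equivalence on bounded below objects. Section \ref{s:van} proves the vanishing theorem for phantom maps, which is used in Section \ref{s:C} to prove Theorem \ref{C}. Theorems \ref{A} and \ref{B} are deduced in Section \ref{s:AB}.

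\subsection*{Notation and conventions}
We fix a universe, to which the word \emph{small} refers. Cohomology of large categories is computed in a bigger universe. Modules are right modules, and $\bD=\bD(\bA)$. For a complex $X$ we write $Z^aX$ and $B^aX$ for cycles and boundaries, $\sigma$ for stupid truncations, and $\tau$ for truncations with respect to a t-structure. Powers are denoted by $X^\Lambda$ and copowers by $X^{(\Lambda)}$, with inclusions $\iota_\alpha$ and projections $p_\alpha$.

\section{Preliminaries}\label{s:prel}

This section contains the tools which do not involve $\bT$.

\subsection{Cohomology of categories}
We use the cohomology of Baues and Wirsching \cite{BW}. A \emph{natural system} $D$ on a category $\bC$ assigns an abelian group $D(f)$ to each morphism, functorially for composition on both sides. An $n$-cochain assigns an element of $D(f_n\cdots f_1)$ to each chain of $n$ morphisms. Bimodules $M\colon\bC^{\op}\times\bC\to\mathrm{Ab}$ are natural systems, and for them $H^*(\bC;M)=\mathrm{Ext}^*(\ZZ[\bC],M)$. Bounded complexes are also allowed as coefficients.

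Write $c_X$ for the pullback of a class $c$ along a diagram $X\colon I\to\bC$. The prism operator shows that
\begin{equation}\label{nat}
t_*c_X=t^*c_Y\qquad\text{for every natural transformation }t\colon X\to Y.
\end{equation}
Consider a full, essentially surjective additive functor to $\bC$ whose kernel $M$ has square zero. It has a section if $H^2(\bC;M)=0$, and any two sections are isomorphic if $H^1(\bC;M)=0$ \cite{BW}. A section preserves finite sums, so it is additive.

We say that $H^q(-;M)$ is \emph{essentially zero} if every small subcategory $\bC_0$ lies in a small $\bC_1$ for which $H^q(\bC_1;M)\to H^q(\bC_0;M)$ is zero.

\begin{lem}\label{global}
If $H^q(-;M)$ is essentially zero for all $q$, then $H^*(\bC;M)=0$.
\end{lem}

\begin{proof}
The cochain groups of the small subcategories form inverse systems which are products of acyclic ones, with one factor for each chain. So there is a spectral sequence $\lim^sH^q(\bC_0;M)\Rightarrow H^{s+q}(\bC;M)$. An essentially zero system has vanishing derived limits.
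\end{proof}

Let $\Fam(\bC)$ be the category of families $x=(x_s)_{s\in S}$ with $S\subseteq\NN$. A morphism $x\to y$ consists of a map $g\colon S\to S'$ and of morphisms $x_s\to y_{g(s)}$. Put $g^*y=(y_{g(s)})_{s\in S}$.

\begin{lem}\label{fam}
Let $D$ be a natural system on $\Fam(\bC)$. Assume that, for every $g\colon S\to S'$, the natural system $(y\to y')\mapsto D(g^*y\to y')$ on $\bC^{S'}$ has zero cohomology. Then $H^*(\Fam(\bC);D)=0$.
\end{lem}

\begin{proof}
For each chain $S_0\to\dots\to S_a$ with composite $g$, take the cochains of $\bC^{S_a}$ with the above coefficients. These form an acyclic double complex, equal to $\Hom(P,D)$ for a double complex $P$ of projective natural systems. It is enough to see that $P$ resolves the constant system $\ZZ$.

Evaluate $P$ at a morphism $x\to y$. Fix a factorization $S\to S_0\to\dots\to S_a\xrightarrow{v}S'$ of its map of index sets. In the other direction we find the chains of the category of compatible factorizations of $x\to y$ through $\bC^{S_a}$, which has the terminal object $v^*y$. What remains is the chain complex of the category of factorizations of $S\to S'$, which also has a terminal object.
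\end{proof}

\subsection{Sparse products}
Let $\lambda$ be an uncountable regular cardinal, and let $\Omega\subset\lambda$ be the set of ordinals of cofinality $\omega$. A \emph{ladder} for $S\subseteq\Omega$ is a strictly increasing sequence with supremum in $S$. We use two standard facts \cite{EM}. The set $\Omega$ splits into $\lambda$ disjoint stationary sets. The ordinals closed under a given finitary function on $\lambda$ form a club. By the second fact, a recursion of length $\omega$ in which each choice can be made arbitrarily large can be run so that its supremum lies in a prescribed stationary subset of $\Omega$.

For an object $X$ of a Grothendieck category, let
\[
X^{[S]}=\bigcup\nolimits_\Lambda X^\Lambda\subseteq X^\lambda,
\]
where $\Lambda$ ranges over the countable subsets of $\lambda$ in which every strictly increasing sequence is a ladder for $S$. This is a left exact functor of $X$, it increases with $S$, and $X^{[\emptyset]}=X^{(\lambda)}$. If $\Lambda$ is a ladder for $S\setminus S'$, then $X^\Lambda$ is a summand of $X^{[S]}$, while the projection to the coordinates $\Lambda$ maps $X^{[S']}$ to $X^{(\Lambda)}$.

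\begin{definition}
Let $M$ be a bimodule which is additive in each variable. An element $\varphi\in M(X,Y)$ is \emph{summable} if there is $\Psi\in M(X^\omega,Y^{(\omega)})$ with $\Psi\iota_n=\iota_n\varphi$ for all $n$. An element $\Phi\in M(X^{[S]},Y^{[S']})$ is \emph{negligible} if $p_\alpha\Phi\iota_\alpha=0$ for all sufficiently large $\alpha<\lambda$.
\end{definition}

The summable elements form a sub-bimodule. We use the word negligible whenever two objects come with maps $\iota_\alpha$ and $p_\alpha$.

\begin{lem}\label{summ}
Assume that $|M(X,Y)|<\lambda$ and that $M(X,-)$ commutes with $\lambda$-filtered colimits. If $S\setminus S'$ is stationary and $\Phi\in M(X^{[S]},Y^{[S']})$, then $p_\alpha\Phi\iota_\alpha$ is summable for all large $\alpha$.
\end{lem}

\begin{proof}
Write $\Phi_{\beta\alpha}=p_\beta\Phi\iota_\alpha$. If the claim fails, then $\Phi_{\alpha\alpha}$ is one and the same non-summable $\varphi$ for all $\alpha$ in an unbounded set $U$. Each $\Phi\iota_\alpha$ comes from the summand of $Y^{[S']}$ supported below some ordinal $s(\alpha)$.

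By the pigeonhole principle we can choose a ladder $\alpha_0<\beta_0<\alpha_1<\beta_1<\cdots$ in $U$ for $S\setminus S'$, such that each term exceeds $s$ of its predecessors and $\Phi_{\beta_m\alpha_n}=\Phi_{\beta_m\beta_n}$ for $m<n$. Map $X^\omega$ to $X^{[S]}$ by using $\iota_{\beta_n}-\iota_{\alpha_n}$ on the $n$-th factor. Then apply $\Phi$, and project to the coordinates $\beta_n$. The resulting element of $M(X^\omega,Y^{(\omega)})$ shows that $\varphi$ is summable, a contradiction.
\end{proof}

The next lemma is how negligible elements will be used.

\begin{lem}\label{retract}
Let $\bC_0\subseteq\bC$ have fewer than $\lambda$ morphisms. Let $\sharp\colon\bC_0\to\bC$ be a functor with natural maps $\iota_\alpha\colon X\to X^\sharp$ and $p_\alpha\colon X^\sharp\to X$ such that $p_\alpha\iota_\alpha=1$, for $\alpha<\lambda$. If all elements of the groups $M(X^\sharp,Y^\sharp)$ are negligible, then $H^*(\bC;M)\to H^*(\bC_0;M)$ is zero.
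\end{lem}

\begin{proof}
By \eqref{nat}, the restriction of $c$ is $p_\alpha c_\sharp\iota_\alpha$ for every $\alpha$. A cocycle representing $c_\sharp$ has fewer than $\lambda$ values, so this cochain is zero for large $\alpha$.
\end{proof}

\subsection{The abelian categories}
From now on $\bA$ is as in Theorem \ref{C}. For a scheme, fix a finite affine open cover and call its finite intersections \emph{charts}. For a chart $U$, the direct image $j_U\colon\Mod\cO(U)\to\bA$ preserves limits, colimits and injectives. For a ring there is only one chart, with $\cO(U)=R$ and $j_U$ the identity.

A module is \emph{torsionless} if it embeds in a power of the ring. Let $\bQ\subset\bA$ consist of the finite sums of objects $j_UM$ with $M$ torsionless. It is closed under $X\mapsto X^{[S]}$.

\begin{lem}\label{resol}
\begin{enumerate}
\item There is a functor $\Ch(\bA)\to\Ch(\bQ)$ which is joined to the identity by natural quasi-isomorphisms. This zigzag preserves $\Ch(\bQ)$ and bounded below complexes. Hence $\bD$ and $\bD^+$ are the localizations of $\Ch(\bQ)$ and $\Ch^+(\bQ)$ at the quasi-isomorphisms.
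\item $\bA$ has a generator $P$ such that, for some $d$, $\Hom(P,Y[n])=0$ whenever $Y\in\bD^{\le0}$ and $n>d$. Hence $\bD$ satisfies the hypotheses of Theorem \ref{C}.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Map $X$ to its \v Cech complex. Then resolve each module of sections $M$ by the free module on $M\setminus\{0\}$ and the kernel of its map to $M$. This resolution is functorial and preserves zero maps, so it applies to complexes. The \v Cech complex preserves $\Ch(\bQ)$ because torsionless modules over a noetherian ring stay torsionless on affine open subsets. Indeed, $(A^I)_f\to(A_f)^I$ is injective, as the $f$-torsion of $A$ is bounded.

(2) Take $P=R$, or $P=\bigoplus_{m\ge0}\mathcal L^{-m}$ with $\mathcal L$ ample. Condition (b) follows because $H^nY\neq0$ implies $\Hom(P,Y[n])\ne0$. The other conditions are standard.
\end{proof}

\begin{lem}\label{slender}
Let $\varphi\colon X\to Y$ be a non-zero morphism of $\bQ$. There is a morphism $\ell\colon Y\to O$ in $\bQ$ such that:
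\begin{enumerate}
\item every morphism $X^\omega\to O$ factors through a finite subproduct;
\item the composite of $\ell\varphi$ with the diagonal $O\to O^\omega/O^{(\omega)}$ is not summable.
\end{enumerate}
In particular, $\varphi$ is not summable.
\end{lem}

\begin{proof}
Choose $O=j_{U'}\cO(U')$ and $\ell$ with $\ell\varphi\ne0$. We may assume $X=j_UM$. Put $A=\cO(U)$ and $B=\cO(U\cap U')$, or $A=B=R$ in the ring case.

A morphism $j_UM'\to O$ which vanishes on $U$ is zero. Indeed, its image on $U'$ is an ideal $K$ supported on $U'\setminus U$. If $I$ is the ideal of this closed set, then $IK=K$, because $K$ is a quotient of a $B$-module. So $K=0$ by Nakayama's lemma. It is therefore enough to prove (1) and (2) for $A$-linear maps to $B$.

There is a finite set $\Xi\subset A$ such that each non-zero $b\in B$ admits $x\in\Xi$ with
\begin{equation}\label{sep}
bx^k\notin\bigcap\nolimits_lBx^l\qquad\text{for all }k.
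\end{equation}
This is clear in case (1) of Theorem \ref{B}. In the other cases $B$ is commutative and noetherian, and no associated prime $\mathfrak p$ is maximal (recall that $\cX$ is Jacobson). For each $\mathfrak p$ pick a maximal ideal $\mathfrak m\supset\mathfrak p$ and an element $x\in A$ lying in $\mathfrak m\setminus\mathfrak p$. Then apply Krull's intersection theorem in $B_{\mathfrak m}$.

(1) Suppose that $f\colon M^\omega\to B$ is non-zero on every tail. Choose $m_n$ in the $n$-th tail such that all the $b_n=f(m_n)$ satisfy \eqref{sep} for the same $x$. Give $V=B/\bigcap_lBx^l$ the Hausdorff topology defined by the subgroups $Bx^l$. Then $V$ is the union of finite sets or finite dimensional subspaces $V_n$, and these are closed and discrete. As $k\to\infty$, the elements $b_nx^k$ are non-zero in $V$ and tend to $0$. So we can choose $k_0<k_1<\cdots$ such that $\sum_{i\le n}b_ix^{k_i}+Bx^{k_{n+1}}$ misses $V_n$ for each $n$. Then $f(\sum_im_ix^{k_i})$ lies in no $V_n$, which is absurd.

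(2) Let $b=\ell\varphi(m)\ne0$, and choose $x$ and $k_0<k_1<\cdots$ with $bx^{k_n}\notin Bx^{k_{n+1}}$. The same relations hold for the image $\bar b$ of $b$ in $B'=B^\omega/B^{(\omega)}$. Suppose that $\Psi\colon M^\omega\to B'^{(\omega)}$ witnesses summability. The $n$-th component of $\Psi((mx^{k_i})_i)$ lies in $\bar bx^{k_n}+B'x^{k_{n+1}}$. So it is non-zero for every $n$, which is absurd.
\end{proof}

In what follows $\lambda$ is always taken sufficiently large with respect to the small set of objects under discussion.

\begin{lem}\label{negl}
Let $X,Y\in\bQ$.
\begin{enumerate}
\item If $S\setminus S'$ is stationary, every morphism $X^{[S]}\to Y^{[S']}$ is negligible.
\item Let $S\subset S'\subset S''$ have stationary differences. A morphism $\Phi\colon X^{[S']}\to Y^{[S']}$ is negligible if its composite to $Y^{[S']}/Y^{[S]}$ extends to $X^{[S'']}$.
\end{enumerate}
\end{lem}

\begin{proof}
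Part (1) follows from Lemmas \ref{summ} and \ref{slender}. For (2), suppose that $p_\alpha\Phi\iota_\alpha=\varphi\ne0$ for all $\alpha$ in an unbounded set $U$. Composing with $\ell$, we may assume $Y=O$.

Each row $p_\alpha\Phi$ vanishes on the summand supported beyond some bound. Otherwise it is non-zero on summands $X^{\Lambda_n}$ for consecutive countable sets $\Lambda_0<\Lambda_1<\cdots$ with supremum in $S'$, against Lemma \ref{slender}(1). Moreover, the image under $\Phi$ of any countable subproduct has bounded support.

Choose consecutive ladders $\Lambda_0<\Lambda_1<\cdots$ in $U$ for $S'\setminus S$, whose union $\Lambda$ has supremum in $S''\setminus S'$. Choose them so that each element lies beyond the bounds attached to the earlier elements and to the earlier ladders. Then $\Phi$, followed by the projection to the coordinates $\Lambda$, restricts to $\varphi^{\Lambda_n}$ on $X^{\Lambda_n}$. This projection maps $O^{[S']}$ to $\bigoplus_nO^{\Lambda_n}$, and $O^{[S]}$ to $O^{(\Lambda)}$. So the given extension yields a morphism
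\[
X^\Lambda\to\bigoplus\nolimits_nO^{\Lambda_n}/O^{(\Lambda_n)}.
\]
Composing it with the product of the diagonals $X\to X^{\Lambda_n}$, we contradict Lemma \ref{slender}(2).
\end{proof}

Fix subsets $S_n\subset\Omega$, for $n\in\ZZ$, which increase with stationary differences. For a complex $X$ define complexes $X^\sharp\subset X^\flat$ by
\[
(X^\sharp)^a=(X^a)^{[S_{2a}]},\qquad(X^\flat)^a=(X^a)^{[S_{2a+1}]}.
\]
For a chain map $f\colon X\to Y$, let $f^\sharp\colon X^\sharp\to Y^\flat$ be the induced map. All these objects come with natural maps $\iota_\alpha$ and $p_\alpha$.

Let $q\colon\sigma^{\ge a}X\to X^a[-a]$ be the projection. We say that $e\colon X^a\to B$ \emph{kills $q$} if $e[-a]q=0$ in $\bD$. In that case $e[-a]$ factors through the connecting map $X^a[-a]\to(\sigma^{\ge a+1}X)[1]$, so $e$ factors through $d\colon X^a\to Z^{a+1}X$.

\begin{lem}\label{back}
\begin{enumerate}
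\item Let $X^a\in\bQ$, and let $B$ be a subobject of an object of $\bQ$. A morphism from $(X^\sharp)^a$ to $B^{[S_m]}$ which factors through $Z^{a+1}X^\sharp$ is negligible if $m\le2a+1$. The same holds for $X^\flat$ if $m\le2a+2$.
\item Let $f\colon X\to Y$ and $f'\colon X'\to Y'$ be morphisms of $\Ch(\bQ)$, and let $e\colon(X^\sharp)^a\to(Y'^\flat)^a$. Assume that, for some $s\colon\sigma^{\ge a}Y^\flat\to(X'^\sharp)^a[-a]$ in $\bD$,
\[
e\circ q=(f'^\sharp)^a\circ s\circ\sigma^{\ge a}f^\sharp.
\]
Then $e$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $Z^{a+1}X^\sharp=(Z^{a+1}X)^{[S_{2a+2}]}$. So the morphism extends to $(X^a)^{[S_{2a+2}]}$, and Lemma \ref{negl}(1) applies. The case of $X^\flat$ is the same.

(2) Let $\tilde X$ be $\sigma^{\ge a}X^\sharp$ with its first term enlarged to $(X^a)^{[S_{2a+1}]}$. The map $\sigma^{\ge a}f^\sharp$ extends to $\tilde f\colon\tilde X\to\sigma^{\ge a}Y^\flat$. The composite $(f'^\sharp)^as\tilde f$ vanishes on $\sigma^{\ge a+1}X^\sharp$. So it equals $\tilde eq$ for some $\tilde e\colon(X^a)^{[S_{2a+1}]}\to(Y'^a)^{[S_{2a+1}]}$.

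The difference between $e$ and the restriction of $\tilde e$ kills $q$, so it is negligible by (1). The composite of $\tilde e$ with the projection modulo $(Y'^a)^{[S_{2a}]}$ also kills $q$, since this projection kills $(f'^\sharp)^a$. So it extends to $(X^a)^{[S_{2a+2}]}$, and $\tilde e$ is negligible by Lemma \ref{negl}(2).
\end{proof}

\section{The bounded below case}\label{s:plus}

In this section $\bT$ is as in Theorem \ref{C}, and we construct a triangle equivalence $\bD^+\to\bT^+$. Note that cohomology detects isomorphisms in $\bT$, and commutes with countable coproducts by (a).

\subsection{Postnikov systems}
We begin with a substitute for summing a geometric series.

\begin{lem}\label{series}
Let $e\colon E^a\to E^{a+1}$ and $i\colon C^{a+1}\to C^a$, for $a\in\ZZ$, be morphisms of $\bT$ with $E^a\in\bT^{\ge a}$. Define $L$ on $\prod_a\Hom(E^a,C^a)$ by $(L\varphi)^a=i\varphi^{a+1}e$. Then $1-L$ is bijective.
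\end{lem}

\begin{proof}
The homotopy colimit of the $E^a$ lies in every $\bT^{\ge n}$, so it is zero. Fix $\varepsilon=(\varepsilon^a)$. For each $b$, the equations $\psi_b^a=i^{a-b}\varepsilon^a+\psi_b^{a+1}e$, for $a\ge b$, therefore have a unique solution $\psi^a_b\colon E^a\to C^b$. By uniqueness $i\psi^a_{b+1}=\psi^a_b$ for $a>b$. Thus $\varphi^a=\psi^a_a$ solves $\varphi-L\varphi=\varepsilon$. Conversely, any solution satisfies $i^{a-b}\varphi^a=\psi_b^a$.
\end{proof}

\begin{definition}
A \emph{system} over $X\in\Ch^+(\bA)$ consists of objects $C^a\in\bT^{\ge a}$ and distinguished triangles
\[
C^{a+1}\xrightarrow{i}C^a\xrightarrow{q}X^a[-a]\xrightarrow{\delta}C^{a+1}[1]
\]
such that $q[1]\delta$ is the differential of $X$. Signs are normalized so that the $\sigma^{\ge a}X$ form a system in $\bD$. A \emph{morphism} of systems over a chain map is a family $C^a\to C'^a$ commuting with $i$ and $q$.
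\end{definition}

The map $q$ identifies $H^a(C^a)$ with $Z^aX$, and $\delta$ is determined by $d\colon X^a\to Z^{a+1}X$. As in $\bD$, a map out of $X^a$ which kills $q$ factors through $Z^{a+1}X$.

Put $E^a=\tau^{\ge a+1}C^a$. Since $i$ identifies $E^{a+1}$ with $\tau^{\ge a+2}C^a$, we get maps $e\colon E^a\to E^{a+1}$. Morphisms $C^a\to C'^a$ which vanish on $H^a$ are the same as morphisms $E^a\to C'^a$. So $L$ acts on families of such morphisms. It commutes with composition by morphisms of systems, and
\[
(L\varphi)^ai=i\varphi^{a+1},\qquad q(L\varphi)^a=0.
\]

\begin{prop}\label{systems}
Every chain map lifts to a morphism between any two given systems. Every $X\in\Ch^+(\bA)$ has a system. The morphisms over the zero chain maps form an ideal $\sK$ of square zero.
\end{prop}

\begin{proof}
Let $f\colon X\to Y$ be a chain map, and let $u^a\colon Z^aX[-a]\to C'^a$ be the map it induces. The obstruction to extending $u^a$ over $C^a$ is the composite
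\[
o^a\colon E^a[-1]\to Z^aX[-a]\xrightarrow{u^a}C'^a.
\]
The object $W=\tau^{\le a+1}C^a$ is the fibre of $X^a[-a]\to Z^{a+1}X[-a]$. So (TR3) gives a map $W\to C'^a$ which restricts to $u^a$ on $Z^aX[-a]$ and to $iu^{a+1}$ on $Z^{a+1}X[-a-1]$. Compose it with the connecting map $E^{a+1}[-1]\to W$. Naturality of truncation triangles gives $o^a=i\,o^{a+1}e[-1]$. Hence $o=0$ by Lemma \ref{series}, and there are maps $g^a\colon C^a\to C'^a$ extending the $u^a$.

By (TR3) there are $\tilde g^a$ with $\tilde g^ai=ig^{a+1}$ and $q\tilde g^a=f^aq$. The difference $\tilde g^a-g^a$ vanishes on $H^a$. Solve $\varphi-L\varphi=\tilde g-g$. Then $g+\varphi=\tilde g+L\varphi$ commutes with $i$ and $q$, so it is the required lift.

A bounded complex has a system, by descending induction on $a$. In general, choose systems $C_m$ over $\tau^{\le m}X$ and morphisms $C_m\to C_{m+1}$ over the inclusions. Let $C^a$ be the homotopy colimit of the $C^a_m$, and choose $i\colon C^{a+1}\to C^a$ compatible with all of them. For $m>a$, the map $C^a_m\to C^a$ is an isomorphism on cohomology in degrees $\le m$. So the cone of $i$ lies in $\bA[-a]$. By (TR3) for $m=a+2$, it is identified with $X^a[-a]$ compatibly with $q$ and $\delta$. This gives a system over $X$.

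Finally, let $\varphi\in\sK$. Then $\varphi^a-(L\varphi)^a$ vanishes on $C^{a+1}$, so
\begin{equation}\label{elem}
\varphi^a-(L\varphi)^a=s^aq\qquad\text{for some }s^a\colon X^a[-a]\to Z^aY[-a]\to C'^a.
\end{equation}
If also $\psi\in\sK$, then $\psi^as^a=0$. Thus $\psi\varphi=L(\psi\varphi)$, and $\psi\varphi=0$.
\end{proof}

We may therefore regard $\sK$ as a bimodule on $\Ch^+(\bA)$.

\begin{lem}\label{Knegl}
If $X,Y\in\Ch^+(\bQ)$, all elements of $\sK(X^\sharp,Y^\sharp)$ and of $\sK(X^\sharp,Y^\flat)$ are negligible.
\end{lem}

\begin{proof}
Compose \eqref{elem} with $q$. We see that $s^a$, regarded as a map to the $a$-th term of the target complex, kills $q$. So it is negligible by Lemma \ref{back}(1). For large $\alpha$, the element $p_\alpha\varphi\iota_\alpha$ is then fixed by $L$, hence zero.
\end{proof}

\subsection{The functor}
A \emph{comparison functor} is an additive functor $F$ from $\bD^+$ or $\bD$ to $\bT$, together with compatible natural isomorphisms $F(X[1])\cong(FX)[1]$ and $H^nF\cong H^n$. It \emph{preserves} a distinguished triangle if the image of that triangle is distinguished.

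\begin{lem}\label{tower}
Let $F$ be a comparison functor, and let $\dots\to Y_1\to Y_0$ be a tower. Assume that, for some $c$, either $Y_n\in\bD^{\ge n-c}$ for all $n$ or $Y_n\in\bD^{\le c-n}$ for all $n$. Suppose that $F$ preserves the triangles $Y_{n+1}\to Y_n\to W_n$ and is bijective on each $\Hom^*(X,W_n)$. Then $F$ is bijective on $\Hom^*(X,Y_0)$.
\end{lem}

\begin{proof}
Both towers have homotopy limit zero, so $\lim$ and $\lim^1$ vanish for $\Hom^*(X,Y_n)$ and for $\Hom^*(FX,FY_n)$. A chase in the long exact sequences shows that the kernels of $F$ form a tower of surjections. Its limit is zero, so the kernels are zero. A second chase now shows that the cokernels form a tower of surjections. Its limit is zero as well.
\end{proof}

\begin{prop}\label{Fplus}
There is a fully faithful comparison functor $F^+\colon\bD^+\to\bT$ which preserves the triangles $\sigma^{\ge a+1}X\to\sigma^{\ge a}X\to X^a[-a]$ for $X\in\Ch^+(\bQ)$.
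\end{prop}

\begin{proof}
By Lemmas \ref{Knegl}, \ref{retract} and \ref{global}, $H^*(\Ch^+(\bQ);\sK)=0$. So we can choose systems functorially on $\Ch^+(\bQ)$, and any two such choices are isomorphic. Let $F^+X$ be the stable value of $C^a$ for $a\ll0$. Then $H^nF^+\cong H^n$, so $F^+$ descends to $\bD^+$. The shift of a system is a system over the shifted complex, so uniqueness gives the isomorphism $F^+(X[1])\cong(F^+X)[1]$. The images of the first two maps of the stated triangles are $i$ and $q$. The image of the third is determined by its effect on cohomology, so it is $\delta$.

By (c), $F^+$ is bijective on $\Hom^*(X,I)$ for $I$ injective. Next consider an exact sequence $0\to M\to I\to M'\to0$ of modules over a chart $U$. It is a pushout of a sequence $0\to M_1\to M_0\to M'\to0$ with $M_0$ free. The triangle of the latter is a rotation of the stupid truncation triangle of $j_UM_1\to j_UM_0$, so it is preserved. Connecting maps of exact sequences in a heart are unique and natural, so the triangle of the former is preserved too.

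Apply Lemma \ref{tower} to the shifted cosyzygies in an injective resolution of $M$. It shows that $F^+$ is bijective on $\Hom^*(X,j_UM)$. Apply it again to the stupid truncations of an arbitrary $Y\in\Ch^+(\bQ)$. It shows that $F^+$ is bijective on $\Hom^*(X,Y)$.
\end{proof}

\subsection{Exactness}\label{ss:exact}
Let $F$ be a comparison functor, and let $X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{h}X[1]$ be distinguished. Choose a distinguished triangle $(Ff,g',h')$ in $\bT$. Then choose $u$ with $ug'=Fg$, and $v\colon FX\to FX$ with $(1+v)[1]\circ h'=Fh\circ u$. The class of $v$ modulo
\begin{equation}\label{ind}
\Hom(FY,FX)\circ Ff+Fh[-1]\circ\Hom(FX,FZ[-1])
\end{equation}
is well defined, since $1+v$ represents a Toda bracket. For the same reason it is natural. Explicitly, if a morphism of triangles has first component $a\colon X\to X'$, then $Fa\circ v$ and $v'\circ Fa$ agree modulo the analogous subgroup of $\Hom(FX,FX')$.

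The class is zero if and only if the triangle is preserved. Indeed, if it is zero, we can change $u$ so that $v=0$. Then $(1,1,u)$ is a morphism of triangles, and $u$ is an isomorphism on cohomology by the five lemma.

Suppose now that $F$ is fully faithful. Then composition with $f$ embeds the quotient by \eqref{ind} into $\Hom(X,Y)/f\Hom(Y,X)f$. We obtain a class
\[
w_f\in\Hom(X,Y)/f\Hom(Y,X)f,
\]
natural in $f$, which vanishes if and only if the triangle on $f$ is preserved.

We filter a chain map $f\colon X\to Y$ by the arrows $f_n\colon X_n\to Y_n$, where
\[
f_{2a}=(\sigma^{\ge a}X\to\sigma^{\ge a}Y),\qquad f_{2a+1}=(\sigma^{\ge a+1}X\to\sigma^{\ge a}Y).
\]
All the inclusions $f_{n+1}\subseteq f_n$ are denoted by $i$.

\begin{prop}\label{plus}
$F^+$ is a triangle equivalence $\bD^+\to\bT^+$.
\end{prop}

\begin{proof}
We show that $w_f=0$ for every morphism $f$ of $\Ch^+(\bQ)$. The proof has three steps. In each of them we work with $f^\sharp$, and then pass to $f$ by means of $p_\alpha(-)\iota_\alpha$ for a large $\alpha$.

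\emph{Step 1: the classes $w_{f_n}$ have representatives $w_n$ which commute with $i$.} For arbitrary representatives, naturality gives $w_ni-iw_{n+1}=f_ns_nf_{n+1}$ with $s_n\colon Y_{n+1}\to X_n$. It suffices to find $t_n\colon Y_n\to X_n$ with $t_ni-it_{n+1}=s_n$, since we can then replace $w_n$ by $w_n-f_nt_nf_n$. The even equations define $t_{2a}$. The odd ones become
\[
t_{2a+1}i=r_a+it_{2a+3},\qquad r_a=s_{2a+1}+s_{2a+2}\colon\sigma^{\ge a+1}Y\to\sigma^{\ge a+1}X.
\]
For $f^\sharp$, the composite $H^{a+1}(r_a)\circ d\colon(Y^\flat)^a\to(X^\sharp)^{a+1}$ is negligible by Lemma \ref{back}(1). So for $f$ we may assume that $H^{a+1}(r_a)$ kills $B^{a+1}Y$. Then $r_a$ factors through $E^a=\tau^{\ge a+1}\sigma^{\ge a}Y$. Lemma \ref{series}, applied in $\bD$, now solves the equations with $t_{2a+1}$ factoring through $E^a$.

\emph{Step 2: the $w_{2a}$ can be chosen to form an element of $\sK(X,Y)$, computed in $\bD$.} Apply Step 1 to $f^\sharp$. By (TR3) there are $e^a\colon(X^\sharp)^a\to(Y^\flat)^a$ with $e^aq=qw_{2a}$. The class $w$ vanishes for arrows between objects of $\bQ$, by Proposition \ref{Fplus} for two-term complexes. Naturality along $\sigma^{\ge a}f^\sharp\to(f^\sharp)^a[-a]$ therefore shows that $e^a$ satisfies the hypothesis of Lemma \ref{back}(2). So $e^a$ is negligible, and the claim follows for $f$.

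\emph{Step 3.} Apply Step 2 to $f^\sharp$. By Lemma \ref{Knegl} the resulting family is negligible. Hence $w_f=0$.

Thus $F^+$ is exact, and its essential image contains $\bT^b$. Every $Y\in\bT^+$ is the homotopy colimit of the $\tau^{\le n}Y$. The functor $F^+$ preserves the coproducts involved, as one checks on cohomology. So the essential image is $\bT^+$.
\end{proof}

\section{A vanishing theorem for phantom maps}\label{s:van}

This section concerns $\bD$ only. We treat two cases at once.

In Case I, $\bC=\Ch(\bA)$, $\sH(X,Y)=\RHom(X,Y)$, and $W_nX=\sigma^{\ge-n}X$.

In Case II, $\bC$ is the category of chain maps, that is, of complexes in the category of arrows of $\bA$. We put $W_nf=f_{-n}$. For $f\colon X\to Y$ and $f'\colon X'\to Y'$ we put
\[
\sH(f,f')=\mathrm{Cone}\bigl(\RHom(Y,X')\xrightarrow{s\mapsto f'sf}\RHom(X,Y')\bigr).
\]

In general statements, objects of $\bC$ are called $X$ and $Y$ in both cases. Let $N=H^{-1}\sH$. Let $\sR(X,Y)$ be the complex, in degrees $0$ and $1$,
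\[
\prod\nolimits_nN(X,\tau^{\ge-n}Y)\xrightarrow{1-\mathrm{shift}}\prod\nolimits_nN(X,\tau^{\ge-n}Y).
\]
Put $N^\infty=H^0\sR$ and $\Ph=H^1\sR$. By the Milnor sequence, $\Ph(X,Y)$ is the kernel of $H^0\sH(X,Y)\to\lim_nH^0\sH(X,\tau^{\ge-n}Y)$.

\begin{thm}\label{vanish}
In both cases $H^*(\bC;\Ph)=0$.
\end{thm}

\subsection{Filtered phantom maps}
We need a second description of $\Ph$. Take the generator $P$ of Lemma \ref{resol} in Case I, and $(P=P)\oplus(0\to P)$ in Case II. Cover each object by the sum of copies of the generator indexed by the non-zero maps to it. Iterating and totalizing gives a functorial resolution $PX\to X$. Put $P_nX=\sigma^{\ge-\lfloor n/2\rfloor}PX$. It maps naturally to $W_nX$.

The complex $P_nX$ is a termwise split countable union of bounded complexes of copowers of the generator, all in degrees $\ge-n$. So for $m\gg n$ we have
\[
N(P_nX,Y)=N(P_nX,\tau^{\ge-m}Y),\qquad N(X,\tau^{\ge-n}Y)=N(P_mX,\tau^{\ge-n}Y).
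\]
Put $UX=\bigoplus_nP_nX$. It follows that $\Ph(UX,Y)=0$, and that restriction is a quasi-isomorphism from $\sR(X,Y)$ to the fibre of $1-\mathrm{shift}$ on $\sR(UX,Y)$. In particular
\[
\Ph(X,Y)=\lim\nolimits^1_nN(P_nX,Y).
\]
Let $\Ph^{\mathrm{fil}}(X,Y)$ be the image of $\prod_nN(W_nX,W_{n+1}Y)$ in this group.

\begin{prop}\label{fil}
If the terms of $X$ and $Y$ are objects (in Case II, arrows) of $\bQ$, then all elements of $\Ph^{\mathrm{fil}}(X^\sharp,Y^\sharp)$ are negligible.
\end{prop}

\begin{proof}
A family $w$ has class zero if there are $u_n\in N(W_nX,W_nY)$, with $u_0=0$, such that $u_{n+1}$ restricts to the sum of $u_n$ and the $n$-th term of $w$. We try to construct the $u_n$ recursively. We will show that each obstruction is a natural function of $w$ alone, and that for $X^\sharp$ and $Y^\sharp$ this function takes negligible values. Then all obstructions vanish for $p_\alpha w\iota_\alpha$ when $\alpha$ is large.

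In Case I, the obstruction to extending over $\sigma^{\ge a}X$ lies in
\[
\Hom(X^a[-a],\sigma^{\ge a}Y)\subseteq\Hom(X^a,Y^a).
\]
It depends only on the composite to $Y^a$, to which the previous $u_n$ does not contribute. It kills $q$, so Lemma \ref{back}(1) applies.

In Case II we index by the filtration $f_n$. We are given $w_n\in N(f_{n+1},f'_n)$ for $n<0$, and we set $w_0=0$. We seek $u_n\in N(f_n,f_n')$ extending $u_{n+1}+w_n$. The obstruction lies in $H^0\sH(f_n/f_{n+1},f'_n)$. This group is $\Hom(X^a,Z^aY')$ for $n=2a$, and $\Hom(Y^a,Z^{a+1}X')$ for $n=2a+1$. It therefore embeds in $H^0\sH(f_n/f_{n+1},g_n)$, where $g_n$ is the following quotient of $f'_n$:
\[
g_{2a}=(X'^a\to Y'^a)[-a],\qquad g_{2a+1}=(X'^{a+1}[-a-1]\to0).
\]
So only the image of $u_{n+1}+w_n$ in $N(f_{n+1},g_n)$ matters.

For $n=2a$, the image of $u_{n+1}$ comes from $N(f_{n+1},(0\to Y'^a[-a]))$, and this group depends only on $X_{n+1}=X_{n+2}$. For $n=2a+1$, the group $N(f_{n+1},g_n)$ depends only on $Y_{n+1}=Y_{n+2}$. In both cases the contribution of $u_{n+1}$ is thus computed after restriction to $f_{n+2}$. There $u_{n+1}=u_{n+2}+w_{n+1}$, and $u_{n+2}$ projects to zero. Hence the obstruction is a natural function of $w_n$ and $w_{n+1}$.

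The values of this function come from $N(f_{n+1},g_n)$ by the connecting map, so they die in $H^0\sH(f_n,g_n)$. For $n=2a$, this is the hypothesis of Lemma \ref{back}(2). For $n=2a+1$, it says that the obstruction $Y^a\to X'^{a+1}$ kills $q$, so Lemma \ref{back}(1) applies.
\end{proof}

\subsection{Cohomology modulo summable elements}
Let $\cJ\subseteq N^\infty$ be the sub-bimodule of summable elements, and let $M=N^\infty/\cJ$. Derived Hom functors on complexes in a Grothendieck category are accessible. So Lemma \ref{summ} shows that, for $\lambda$ large and $S\setminus S'$ stationary, all elements of $M(X^{[S]},Y^{[S']})$ are negligible.

\begin{prop}\label{modsum}
$H^q(-;M)$ is essentially zero on $\bC$ for every $q\ge2$.
\end{prop}

\begin{proof}
Fix a small subcategory $\bC_0$. The auxiliary objects below depend only on $\bC_0$. Let $c$ be a class of degree $q$ on a small full subcategory containing all of them.

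\emph{Step 1: $c$ vanishes on complexes.} Let $\Delta_q$ be the full subcategory of the simplex category on $[0],\dots,[q]$. By the Dold--Kan correspondence, functors $\Delta_q^{\op}\to\bC$ are the same as complexes $Y_q\to\dots\to Y_0$ in $\bC$. This correspondence is a Morita equivalence between $\ZZ[\Delta_q]$ and the linear quiver with the relations $d^2=0$. Hence the cohomology of a bimodule $\mathsf E$ on $\Delta_q^{\op}$ is computed by the normalized parts of the groups $\mathsf E(n,m)$ with $n\ge m$. They are placed in degree $n-m$, with the differential of a Hom complex. In particular, $H^q(\Delta_q^{\op};M(Y,Y'))$ is a quotient of $M(Y_q,Y'_0)$.

Given a complex $Y$, let $Y'$ be the pushout of $Y^{(\lambda)}$ along $Y_q^{(\lambda)}\to Y_q^{[\Omega]}$. Only the terms in degrees $q$ and $q-1$ change, so $Y'_0=Y_0^{(\lambda)}$. The maps $\iota_\alpha$ and $p_\alpha$ exhibit $Y$ as a retract of $Y'$. The class $c_{Y'}$ is represented by a negligible element, so $c_Y=0$.

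\emph{Step 2: encoding $\bC_0$ in a complex.} Let $\Gamma$ be the semi-simplicial set whose $n$-simplices, for $n\le q$, are the chains of $n$ morphisms of $\bC_0$ with strictly increasing labels $k_0<\dots<k_n$ in $\NN$. The faces of each simplex are distinct. Without the bound on $n$, the two-sided bar complex on such chains is still a resolution: cone off a cycle at its target, using a new largest label. So $H^q(\bC_0;M)$ injects into the cohomology $H^q(\Gamma;M)$ of the cochains on $\Gamma$.

Adjoin degeneracies to $\Gamma$, and let $J$ be its category of simplices of dimension $\le q$, with projection $\pi\colon J\to\Delta_q^{\op}$. Write $\rho\le\sigma$ if the non-degenerate support of $\rho$ is a face of that of $\sigma$. First vertices define a diagram $X\colon J\to\bC_0$. Define a bimodule on $\Delta_q^{\op}$ by
\[
\mathsf E(n,m)=\prod_{\dim\sigma=n}\ \bigoplus_{\dim\rho=m,\ \rho\le\sigma}M(X_\sigma,X_\rho).
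\]
A chain in $J$ is a chain in $\Delta_q^{\op}$ together with an initial simplex. So there is a natural map $H^*(J;M(X,X))\to H^*(\Delta_q^{\op};\mathsf E)$.

The normalized complex of $\mathsf E$ consists of families $e(\sigma,\rho)$ indexed by non-degenerate pairs $\rho\le\sigma$. Send such a family to the cochain
\[
\sigma\mapsto\sum\nolimits_v(v\to\text{last vertex of }\sigma)\circ e(\sigma,v),
\]
where $v$ ranges over the vertices of $\sigma$. Up to signs this is a chain map to the cochains on $\Gamma$. The composite
\[
H^*(\bC_0;M)\to H^*(\Delta_q^{\op};\mathsf E)\to H^*(\Gamma;M)
\]
makes sense for every bimodule, and is a morphism of $\delta$-functors. It is the restriction map in degree $0$, hence in all degrees by universality. So it suffices to show that $c_X$ dies in $H^q(\Delta_q^{\op};\mathsf E)$.

Choose a large $\lambda>|\Gamma|$ and disjoint stationary sets $T_\sigma\subset\Omega$, for $\sigma\in\Gamma$. Put
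\[
X^+_\rho=X_\rho^{[T(\rho)]},\qquad T(\rho)=\bigcup\nolimits_{\sigma\ge\rho}T_\sigma,\qquad Y_m=\bigoplus\nolimits_{\dim\rho=m}X^+_\rho.
\]
Then $X^+$ is a diagram on $J$, $Y$ is a diagram on $\Delta_q^{\op}$, and there is a natural inclusion $X^+\to\pi^*Y$. By Step 1 (with a larger cardinal) and \eqref{nat}, the image of a cocycle for $c_{X^+}$ is the coboundary of a cochain $b$ with values in the groups $M(X_\sigma^+,Y_m)$.

Consider the component of such a value in $\bigoplus_{\rho\not\le\sigma}X^+_\rho$. This object maps naturally to $(\bigoplus_{\rho\not\le\sigma}X_\rho)^{[\Omega\setminus T_\sigma]}$, where for degenerate $\sigma$ we use the set attached to its support. Since $T_\sigma\subseteq T(\sigma)$, the component is negligible. So for large $\alpha$, the cochain $p_\alpha b\iota_\alpha$ takes values in $\mathsf E$. Its coboundary represents the image of $p_\alpha c_{X^+}\iota_\alpha=c_X$.
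\end{proof}

\subsection{Proof of Theorem \ref{vanish}}
We need two properties of summable elements.

\begin{lem}\label{harmless}
\begin{enumerate}
\item If $\psi\in N^\infty(X,Y)$ is summable, so is $\psi^{(\omega)}\in N^\infty(X^{(\omega)},Y^{(\omega)})$.
\item A summable $\psi\in N^\infty(UX,Y)=\prod_nN(P_nX,Y)$ has class zero in $\Ph(X,Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Use the map $(X^{(\omega)})^\omega\to X^{\omega\times\omega}$ and a bijection $\omega\times\omega\cong\omega$.

(2) Let $\Psi$ witness summability. Let $D_k\colon P_kX\to(UX)^\omega$ have $m$-th component $P_kX\to P_mX\subseteq UX$ for $m\ge k$, and zero for $m<k$. Let $v_k$ be $\Psi D_k$ followed by the sum $Y^{(\omega)}\to Y$. Then $v_k-v_{k+1}|_{P_kX}$ is the $k$-th component of $\psi$.
\end{proof}

Let $\bar\sR$ be the cone of $\cJ\to\sR$. Its cohomology is $M$ in degree $0$ and $\Ph$ in degree $1$.

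By Lemma \ref{global}, it is enough to show that $H^p(-;\Ph)$ is essentially zero. Fix a small $\bC_0$. As $\Ph$ inverts quasi-isomorphisms, Lemma \ref{resol} lets us assume that the objects of $\bC_0$ have terms in $\bQ$. Choose a small full subcategory $\bC_1$ which contains $\bC_0$ and its image under $\sharp$, and is closed under countable sums and the functors $W_n$.

Let $c\in H^p(\bC_1;\Ph)$ be the restriction of a class on a sufficiently large small subcategory. By Proposition \ref{modsum}, $c$ has zero image in $H^{p+2}(\bC_1;M)$. So it lifts to $\gamma\in H^{p+1}(\bC_1;\bar\sR)$. We will show that $c$ comes from $H^p(\bC_1;\Ph^{\mathrm{fil}})$. Then $c$ vanishes on $\bC_0$, by Proposition \ref{fil} and Lemma \ref{retract}.

\emph{Step 1: $\gamma$ is diagonal on direct sums.} Consider a morphism $x\to y$ of $\Fam(\bC_1)$ over $g\colon S\to S'$. The complex $\sR(\bigoplus x,\bigoplus y)$ is the sum of its diagonal part $\prod_s\sR(x_s,y_{g(s)})$ and of the complementary off-diagonal part.

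By Lemma \ref{harmless}(1), $\cJ$ is stable under any operation which acts on each component $x_s\to\bigoplus y$ by a finite sum of pre- and post-compositions, possibly depending on $s$. In particular, $\cJ$ splits in the same way. We get a natural subsystem $\bar\sR^{\mathrm d}$ of $\bar\sR$ on $\Fam(\bC_1)$. We claim that the quotient has zero cohomology.

Let $D$ be one of the three terms of the quotient. By Lemma \ref{fam}, we may fix $g$ and work on $\bC_1^{S'}$. Choose pairwise comaximal monic polynomials $\phi_s\in\ZZ[t]$, for instance $\phi_0=t$ and $\phi_{s+1}=1+t\phi_0\cdots\phi_s$. Put $\tilde y=(y_s\otimes\ZZ[t]/\phi_s)_s$. Multiplication by $t$ makes $y\mapsto\tilde y$ a functor on the product of $\bC_1^{S'}$ with the monoid $\NN$.

The cohomology of $\NN$ with coefficients in $D(g^*\tilde y\to\tilde y')$ is computed by $t_l-t_r$, the difference of post- and pre-composition with $t$. On the component indexed by $s$, put $\phi=\phi_{g(s)}$. Then $\phi(t_r)=0$, while $\phi(t_l)$ is invertible because we are off the diagonal. As $t_l-t_r$ divides $\phi(t_l)-\phi(t_r)$, it is invertible. Its inverse is an operation of the kind just described, so it preserves $\cJ$.

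Hence pullback along $y\mapsto\tilde y$ kills all classes. Since $y$ is a natural retract of $\tilde y$, the claim follows. Thus the pullback of $\gamma$ to $\Fam(\bC_1)$ lifts to a class $\gamma^{\mathrm d}$ with coefficients in $\bar\sR^{\mathrm d}$. On one-element families it is $\gamma$.

\emph{Step 2: the telescope.} For $X\in\bC_1$, consider the diagram
\[
(W_nX)_n\rightrightarrows(W_nX)_n
\]
in $\Fam(\bC_1)$, given by the identity and by the inclusions $W_nX\to W_{n+1}X$. It maps to the one-element family $X$. Let $\mathsf B(X,Y)$ be the cochain complex of the category $\bullet\rightrightarrows\bullet$, with coefficients in $\bar\sR^{\mathrm d}$ evaluated on the diagrams of $X$ and $Y$.

There are no phantom maps to a bounded below object. So $\bar\sR^{\mathrm d}$ has cohomology only in degree $0$ on these families. Hence $\mathsf B$ has cohomology in degrees $0$ and $1$, and $H^1\mathsf B(X,Y)$ is a quotient of $\prod_nN(W_nX,W_{n+1}Y)$.

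Let $\mathsf B'(X,Y)$ be the fibre of $1-\mathrm{shift}$ on $\bar\sR(UX,Y)$. The maps $P_nX\to W_nX$ and $W_nY\to Y$ give morphisms
\[
\mathsf B\to\mathsf B'\leftarrow\bar\sR.
\]
By \eqref{nat}, $\gamma^{\mathrm d}$ and $\gamma$ have the same image in $H^{p+1}(\bC_1;\mathsf B')$.

Since $\Ph(UX,Y)=0$, the complex $\mathsf B'$ also has cohomology only in degrees $0$ and $1$. By Lemma \ref{harmless}(2), the map $\Ph=H^1\bar\sR\to H^1\mathsf B'$ is an isomorphism. Under it, the image of $H^1\mathsf B$ is $\Ph^{\mathrm{fil}}$. Projecting the three complexes onto $H^1$, we conclude that $c$ comes from $H^p(\bC_1;\Ph^{\mathrm{fil}})$. \qed

\section{Proof of Theorem \ref{C}}\label{s:C}

We now extend $F^+$ to all complexes, and then prove that the extension is fully faithful and exact.

\subsection{Extending the functor}
By (b), the homotopy limit of a Postnikov tower in $\bT^+$ has that tower as its truncations. By non-degeneracy, every $Y\in\bT$ is the homotopy limit of the $\tau^{\ge-n}Y$. So the functor from $\bT$ to the category of Postnikov towers in $\bT^+$ is full and essentially surjective, and its kernel is $\lim^1_n\Hom(X,\tau^{\ge-n}Y[-1])$.

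An element of the kernel factors through $\prod_n\tau^{\ge-n}Y[-1]$, and is killed by every map to a bounded below object. So the kernel has square zero. Its description is natural in $Y$, because a morphism of homotopy limits provided by (TR3) differs from any other lift by an element of the kernel.

By Proposition \ref{plus}, the category of towers is the same for $\bT$ as for $\bD$, and the kernel is the bimodule $\Ph$ of Case I. Pull this extension back to $\Ch(\bA)$. By Theorem \ref{vanish} it has a section, unique up to isomorphism. The section inverts quasi-isomorphisms, and by uniqueness it commutes with the shift. We obtain an essentially surjective comparison functor $F\colon\bD\to\bT$ which extends $F^+$.

\subsection{Full faithfulness}

\begin{lem}\label{trunc}
$F$ preserves the triangles $\tau^{\le b}Y\to Y\to\tau^{>b}Y$.
\end{lem}

\begin{proof}
First let $X$ be a complex such that $X^b\in\bQ$ and $X^{b+1}$ is a subobject of an object of $\bQ$. We show that $F$ preserves the triangle $\sigma^{>b}X\xrightarrow{i}X\to\sigma^{\le b}X$. Let $v$ represent its obstruction class from Section \ref{ss:exact}.

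The corresponding triangle for $\tau^{\ge b}X$ is preserved, as it lies in $\bD^+$. By naturality, $v$ is the sum of a map factoring through $Fi$ and of a map factoring through $\coker(d^{b-1})[-b-1]$. Hence $H^{b+1}(v)\circ d^b$ has the form
\[
X^b\to Z^{b+1}X\to\coker(d^{b-1})\xrightarrow{d}B^{b+1}X.
\]
For $X^\sharp$ we have $B^{b+1}X^\sharp\subseteq(X^{b+1})^{[S_{2b}]}$, so this map is negligible by Lemma \ref{back}(1). Therefore, for $X$, we can choose $v$ so that $H^{b+1}(v)$ kills $B^{b+1}X$.

The fibre of $Fi$ lies in $\bT^{\le b+1}$, and its map to $F\sigma^{>b}X\in\bT^{\ge b+1}$ has image $B^{b+1}X$ in cohomology. So $v$ kills the fibre and factors through $Fi$. The obstruction is thus zero.

Now let $Y\in\Ch(\bQ)$. Apply the above to the complex $\sigma^{\le b}Y\to B^{b+1}Y$, which is quasi-isomorphic to $\tau^{\le b}Y$. We find that $F$ preserves the triangle
\[
\tau^{\le b}Y\to\sigma^{\le b}Y\to B^{b+1}Y[-b]\xrightarrow{e}(\tau^{\le b}Y)[1].
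\]
By (TR3), the connecting map of the truncation triangle of $Y$ is $er$, where $r\colon\tau^{>b}Y\to B^{b+1}Y[-b]$ is induced by $Y\to\sigma^{\le b}Y\to B^{b+1}Y[-b]$. This $r$ is unique, because there are no non-zero maps from $(\tau^{\le b}Y)[1]$ to $B^{b+1}Y[-b]$. The same argument in $\bT$ shows that the connecting map of the truncation triangle of $FY$ is $Fe\circ Fr$.
\end{proof}

If $W\in\bD^+$, then $F$ is bijective on $\Hom^*(X,W)$, since in each degree $X$ can be replaced by a truncation. Apply Lemmas \ref{trunc} and \ref{tower} to the tower
\[
\dots\to\tau^{\le-2}Y\to\tau^{\le-1}Y\to Y.
\]
We conclude that $F$ is fully faithful, hence an equivalence of categories.

\subsection{Exactness}
The class $w_f$ of Section \ref{ss:exact} is now defined for every chain map $f\colon X\to Y$. In the notation of Case II,
\[
w_f\in\Hom(X,Y)/f\Hom(Y,X)f\subseteq H^0\sH(f,f).
\]
It is natural in $f$, and it vanishes on bounded below arrows by Proposition \ref{plus}. Naturality along $f\to\tau^{\ge-n}f$ shows that $w_f\in\Ph(f,f)$. Thus $w$ is an element of $H^0(\bC;\Ph)$, which is zero by Theorem \ref{vanish}. So $F$ preserves all distinguished triangles. This proves Theorem \ref{C}. \qed

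\section{Proofs of Theorems \ref{A} and \ref{B}}\label{s:AB}

It remains to construct the t-structures. We use Brown representability \cite{Ne2}, which also provides products in a compactly generated category. We also use that a set of compact objects generates a t-structure \cite[Theorem A.1]{AJS}. Its aisle is the closure of the set under coproducts, extensions and positive shifts, and it satisfies (a).

\subsection{Rings}
The t-structure generated by $G$ is non-degenerate. Its heart is $\Mod R$, and its cohomology functor is $\Hom(G,-)$ \cite[Theorem 1.3]{HKM}. Products are t-exact, so (b) holds.

For an injective module $I$, let $\hat I$ represent $\Hom_R(H^0(-),I)$. Evaluating at the shifts of $G$ shows that $\hat I$ is the object $I$ of the heart. So (c) holds, and Theorem \ref{B} follows from Theorem \ref{C}. \qed

\subsection{Schemes}
Identify $\bT^c$ with $\Perf(\cX)$, which is the category of compact objects of $\bD$ \cite{BN,Ne2}. For $Y\in\bT$ put
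\[
\cH^nY=\colim_{K\to Y}H^nK\in\Qcoh(\cX),
\]
where the filtered colimit ranges over the maps from compact objects. By \cite[Section 2]{Kr}, $\cH^0$ is a homological functor which preserves coproducts, and the same formula in $\bD$ gives the usual cohomology. Fix an ample line bundle $\mathcal L$. We need two observations.

(i) \emph{$\cH^nY$ is generated by the images of the maps $\mathcal L^{-m}[-n]\to Y$, for $m\ge0$.} Indeed, this is true for every compact $K$.

(ii) \emph{If $\cH^*Y=0$, then $Y=0$.} Let $K\to Y$ be a map from a compact object. As $H^*K$ is coherent and bounded, this map factors successively as $K\to K_1\to K_2\to\dots\to Y$, with each $K_m$ compact and each transition map zero on cohomology. The homotopy colimit of the $K_m$ in $\bD$ is zero. Hence $K\to K_m$ is zero for large $m$, and so is $K\to Y$.

Give $\bT$ the t-structure generated by the $\mathcal L^{-m}$. Then $\cH^{>0}$ vanishes on $\bT^{\le0}$, and $\cH^{<0}$ vanishes on $\bT^{\ge0}$ by (i). Applying (ii) to truncations, we see that these vanishing conditions characterize $\bT^{\le0}$ and $\bT^{\ge0}$. So the t-structure is non-degenerate, and $\cH^0$ is exact and faithful on its heart.

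Let $d$ be the cohomological dimension of $\cX$. The condition that $\Hom(\mathcal L^{-m},Y[n])=0$ for all $m$ and all $n>d$ holds for the generators, hence on $\bT^{\le0}$. It is stable under products, and by (i) it implies $Y\in\bT^{\le d}$. This proves (b).

For an injective $I\in\Qcoh(\cX)$, let $\hat I\in\bT$ represent $\Hom(\cH^0(-),I)$. On compact objects, $\hat I$ represents the same functor as $I\in\bD$. Hence $\hat I$ lies in the heart, and the universal map $\cH^0\hat I\to I$ is an isomorphism. So $\cH^0$ is bijective on morphisms from the heart to $\hat I$.

Since $\cH^0$ is exact and faithful, every object of the heart is the kernel of a map between two objects of the form $\hat I$. It follows that $\cH^0$ is an equivalence from the heart to $\Qcoh(\cX)$. Condition (c) is then the defining property of $\hat I$. Theorem \ref{A} now follows from Theorem \ref{C}. \qed

\end{document}
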